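\documentclass[3p,times]{elsarticle}

\usepackage{amsmath,amssymb,amsthm,mathtools,bbm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\dv}{\bar{\rmd}v}
\newcommand{\vep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\cf}{\mathbbm{1}}
\newcommand{\bn}{\bar n}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcN}{\mathcal{N}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{frontmatter}

\title{Stability and Breakdown of the Condensed State in the bosonic Boltzmann--Nordheim Equation without Isotropy}
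\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatially homogeneous Boltzmann--Nordheim equations for a three-dimensional Bose fluid with a condensate. We keep both the three-wave and the four-wave collisions, and we do not assume that the velocity distribution is isotropic. We prove that a condensed equilibrium is nonlinearly stable under perturbations invariant under a group $G\subset O(3)$ if and only if $G$ fixes no nonzero vector. For such groups, and in particular for even data, small perturbations give unique global solutions which relax exponentially fast. Without symmetry the equations are ill-posed: a smooth perturbation $\vphi$, compactly supported away from the origin, admits no regular solution on any time interval if $\int \vphi(v)\,v|v|^{-3}\rmd v\neq0$. Breakdown in arbitrarily short times also occurs for weak entropy solutions with Rayleigh--Jeans bounds, even if the condensate is allowed to move. The dichotomy comes from an inequality for Legendre polynomials, which shows that near the condensate the linearized three-wave operator is dissipative in every angular mode except the dipole.
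\end{abstract}

\end{frontmatter}

\section{Introduction}\label{sec:intro}

Below its critical temperature a Bose gas separates into a normal fluid and a condensate, whose particles all have the same velocity. The standard kinetic model for a weakly interacting gas is the Boltzmann--Nordheim equation, with the collision operator
\begin{equation}\label{eq:C4}
\mcC_4[f](v)=\int\rmd\Sigma\,\big[f_2f_3(1+f+f_1)-ff_1(1+f_2+f_3)\big],\qquad
\rmd\Sigma=\pi^{-2}\delta(x+x_1-x_2-x_3)\,\rmd v_2\rmd v_3 .
\end{equation}
Here $v_1=v_2+v_3-v$, $f_j=f(v_j)$ and $x_j=|v_j|^2$. Throughout the paper $x=|v|^2$, $\hat v=v/|v|$ and $\dv=\rmd v/(2\pi)$, so that $\dv=\sqrt x\,\rmd x$ on isotropic functions. Mass and energy are $\rho[f]=\int f\,\dv$ and $e[f]=\int xf\,\dv$.

A homogeneous state with a condensate at rest has the form $n\delta_0+f\,\dv$. Inserting it in (\ref{eq:C4}) leads to the two-fluid system \cite{ST,Spohn,BL}
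\begin{equation}\label{eq:system}
\partial_tf=\mcC_4[f]+n(t)\,\mcC_3[f],\qquad n(t)=M-\rho[f_t],
\end{equation}
where $M$ is the total mass. The three-wave operator is $\mcC_3[f]=x^{-1/2}(Q[f]+\Lambda f)$, with
\begin{align}
Q[f](v)&=2\int_0^{x/2}\!\rmd y\,\av{f(\eta)\big(f(v-\eta)-f(v)\big)}_-
-2f(v)\int_{x/2}^x\!\rmd y\,\av{f(\eta)}_-\nonumber\\
&\quad+2\int_0^\infty\!\rmd y\,\av{f(\eta)\big(f(v+\eta)-f(v)\big)+f(v)f(v+\eta)}_+,\label{eq:Q}\\
\Lambda f(v)&=-xf(v)+2\int_0^\infty\!\rmd y\,\av{f(v+\eta)}_+ .\nonumber
\end{align}
The brackets $\av{\cdot}_-$ and $\av{\cdot}_+$ are the averages over the circles $\{|\eta|^2=y,\ \eta\perp v-\eta\}$ and $\{|\eta|^2=y,\ \eta\perp v\}$. After scaling the temperature to one, the condensed equilibria are $f=N(x):=(\rme^x-1)^{-1}$, $n=\bn>0$. They have the Rayleigh--Jeans singularity $1/x$ at the velocity of the condensate.

Bandyopadhyay and Lukkarinen \cite{BL} studied the isotropic linearization of $\mcC_3$ around $N$ as a step towards a nonlinear stability theorem. To our knowledge, all rigorous work on (\ref{eq:system}) assumes isotropy, and no non-isotropic solution with $n>0$ has been constructed, even for a short time. In this paper we determine exactly how much symmetry stability requires. We call a solution regular if $f_t=a(t)/x+O(x^{b-1})$ for some $b>0$, with corresponding bounds on derivatives and tails; the definition is in Section \ref{sec:spaces}. Our results are the following.

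\begin{itemize}
\item Let $G\subset O(3)$ fix no nonzero vector, for instance $G=\{\pm1\}$. Then every small $G$-invariant perturbation of a condensed equilibrium has a unique global $G$-invariant regular solution, and it converges to equilibrium exponentially fast (Theorem \ref{thm:stab}). The case $G=O(3)$ is the problem which motivated \cite{BL}.
\item Let $f_0=N+\vphi$ with $\vphi\in C_c^\infty(\R^3\setminus\{0\})$ and $\int\vphi(v)\,v|v|^{-3}\rmd v\ne0$. Then there is no regular solution on any time interval (Theorem \ref{thm:non}). Thus generic smooth perturbations have no regular solution, and the condition on $G$ is necessary.
\item This failure is not cured by dropping regularity or by letting the condensate move. There are perturbations tending to zero in the Schwartz space for which no weak entropy solution keeps two-sided Rayleigh--Jeans bounds, with constants tending to infinity, for times tending to zero (Theorem \ref{thm:weak}).
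\end{itemize}

The linearized three-wave operator has a point singularity, a collision rate $x^{-1/2}$ at the origin, and a line singularity $1/|x-y|$ in its kernel. On isotropic functions it generates a Markov process. On other functions it does not, and its off-diagonal part is as singular as its diagonal part. Our main observation, Lemma \ref{lem:margin}, is that on spherical harmonics of degree $\ell\ge2$ the diagonal part still dominates near the origin, uniformly in $\ell$. For $\ell=1$ it does not. There the operator is conjugate to a symmetric random walk in $\ln x$, which is recurrent. As for the Laplacian in the plane, no boundary condition can then be imposed at the origin, and the Rayleigh--Jeans bound amounts to such a condition.

Several of our tools are borrowed. The splitting $f=a(t)N+r$, combined with a change of the time variable, follows \cite{EMV,Eloc}. From \cite{BL} we take the regularization of the line singularity and the control of an integral operator by a potential through a weight function. The passage from $L^2$ decay to weighted $L^\infty$ decay is in the spirit of \cite{Guo}. Expansions of these collision operators in spherical harmonics appear in \cite{EVa,EPV}.

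The paper is organized as follows. Section \ref{sec:lin} introduces the function spaces and the linearized operator, and proves a spectral gap in a weighted $L^2$ space. Section \ref{sec:global} contains the stability theorem and Section \ref{sec:dipole} the two non-existence theorems; these two sections are essentially independent. The estimates for the collision integrals and the computations with Legendre polynomials are in the appendices.

\subsection{Physical motivation and earlier results}

The system (\ref{eq:system}) was used by Semikoz and Tkachev \cite{ST} to continue isotropic solutions after their blow-up. Spohn \cite{Spohn} showed that the singularity $a(t)/x$ is what allows the normal fluid to feed the condensate. Lu \cite{Lu04,Lu05} constructed global isotropic measure solutions and proved their convergence to equilibrium. Finite time condensation was proved by Escobedo and Vel\'azquez \cite{EV}, and an algebraic rate of convergence by Cai and Lu \cite{CL}; see \cite{LL} for recent results on degenerate kernels. These solutions are not known to have the behaviour $a(t)/x$.

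For the isotropic three-wave system, weak solutions were constructed in \cite{CE} and the linearized problem was solved in \cite{Elin,BL}. Escobedo \cite{Eloc} obtained local classical solutions of its wave turbulence approximation for special data.

Without isotropy, the known solutions of the Boltzmann--Nordheim equation are bounded and have no condensate. They are local in time \cite{BE}, or at high temperature \cite{LiLu}, or close to vacuum or to a non-condensed equilibrium \cite{OW}. Non-isotropic results with a condensate, such as \cite{ET,AN}, concern low temperature models with a different dispersion relation or with cut-offs.

The mechanism behind our negative results is a kinetic form of Landau's criterion \cite{Landau}. Since momentum is conserved, collisions drive the normal fluid near the condensate towards a drifting equilibrium $N(x-u\cdot v)$. For the dispersion relation $|v|^2$ the critical velocity is zero: for every $u\ne0$ this function is negative on a ball. A symmetry which fixes no vector forces $u=0$. Otherwise a drift is generated, and since the collision rate is unbounded it reaches the origin at once. We do not exclude measure solutions with a different singularity for such data, and their existence remains open.

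\section{The Linearized Operator and Its Spectral Gap in a Weighted $L^2$-space}\label{sec:lin}

\subsection{Function spaces}\label{sec:spaces}

Fix parameters $0<b\le1/100$, $1/2<\theta<1$ and $s>3$. For $\beta\in\{0,b\}$ let
\[
\Gamma_\beta(x)=x^{\beta-1}\quad(x\le2),\qquad \Gamma_\beta(x)=2^{\beta-1}\rme^{-\theta(x-2)}\quad(x\ge2),
\]
and put $\Gamma=\Gamma_b$ and $V(x)=x^{-1/2}+x^{1/2}$. Note that $\Gamma(x)\le x^{b-1}$ for all $x$. Let $g_\ell(x)$ be the projection of $g(\sqrt x\,\cdot)$ on the spherical harmonics of degree $\ell$, and let $Eg=\partial_x(xg)$ at fixed $\hat v$. For a weight $W$ we set
\[
|g(x)|_s=\sup_{\ell\ge0}\,(1+\ell)^s\norm{g_\ell(x)}_{L^2(S^2)},\qquad
\norm g_W=\operatorname*{ess\,sup}_{x>0}\frac{|g(x)|_s+|Eg(x)|_s}{W(x)},
\]
with the normalized measure on $S^2$. Our spaces for solutions and for sources are
\[
X=\{g=\alpha N+r:\ \norm g_X:=|\alpha|+\norm r_\Gamma<\infty\},\qquad Y=\{F:\ \norm F_Y:=\norm F_{V\Gamma}<\infty\}.
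\]
We write $\norm g^0_X$ for the norm of $X$ with the term $Er$ omitted. A normalized harmonic of degree $\ell$ has $C^1$ norm $O((1+\ell)^{3/2})$. Hence $|g|+|v||\nabla g|\lesssim\norm g_X\Gamma_0$, and the integrals in (\ref{eq:Q}) converge absolutely for $f\in X$.

A \emph{regular solution} on $[0,T]$ is a continuous function $f$ on $[0,T]\times(\R^3\setminus\{0\})$ with $\sup_t\norm{f_t}_X<\infty$ and $n(t)>0$, which satisfies (\ref{eq:system}) pointwise. By dominated convergence and the next lemma, $n$ and $\partial_tf$ are then continuous. So is $a(t)=\lim_{v\to0}xf_t(v)$, since the limit is uniform in $t$.

Let $\mcL_3$ and $\mcL_4$ be the linearizations of $\mcC_3$ and $\mcC_4$ at $N$, and $\mcL=\bn\mcL_3+\mcL_4$. These operators commute with $O(3)$. On $g(x)Y_\ell(\hat v)$, with $Y_\ell$ a harmonic of degree $\ell$, they therefore act through an operator on the profile $g$ which depends only on $\ell$. The following lemma is proved in Appendix \ref{app:coll}.

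\begin{lemma}\label{lem:coll}
i) The norm $|\cdot|_s$ of any multilinear term of $\mcC_4$ or $Q$ is at most a constant times the same term evaluated on the isotropic functions $|g|_s$. The same holds for $|\cdot|_0$, with one factor measured in $|\cdot|_0$ and the others in $|\cdot|_{s'}$, for any $s'>3$.

ii) If all factors are $O(\Gamma_0)$, each term of $\mcC_4$ is locally bounded, is $O(x^{-1}\ln^2x)$ as $x\to0$, and is $O(\sqrt x\,\Gamma_0)$ as $x\to\infty$.

iii) $\mcC_4$ is a sum of bounded multilinear maps from $X$ to $Y$. The maps $x^{-1/2}Q$ and $x^{-1/2}\Lambda$ are bounded from $\norm\cdot_\Gamma$ to $Y$. In these bounds only one factor at a time is differentiated.

iv) $\mcL_4=-\nu_4+K_4$, where $\nu_4\ge0$ and $\nu_4+|x\nu_4'|\lesssim\ln^2x+\sqrt x$. For profiles with $|g|+|Eg|\le\Gamma_0$, the ratio $(|K_4g|+|EK_4g|)/(V\Gamma)$ is bounded and tends to zero as $x\to0$ and as $x\to\infty$, uniformly in $g$ and $\ell$.
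\end{lemma}

For orthogonal vectors $\xi,\eta$ define
\[
J[f]=f(\xi)f(\eta)-f(\xi+\eta)\big(1+f(\xi)+f(\eta)\big),\qquad \Delta\phi=\phi(\xi+\eta)-\phi(\xi)-\phi(\eta),
\]
and let $\av\cdot$ be the average over all such pairs with $|\xi|^2=x$ and $|\eta|^2=y$. For $f\in X$ and $y\le x$ we have $|J[f]|\lesssim\Gamma_0(x)\Gamma_0(y)\sqrt{y/x}+\Gamma_0(x+y)(1+\Gamma_0(x))$. Fubini's theorem therefore gives
\begin{equation}\label{eq:weak}
\int\phi\,\mcC_3[f]\,\dv=\iint\rmd x\,\rmd y\,\av{J[f]\,\Delta\phi}\qquad\text{if }|\phi|\lesssim\sqrt x\,\rme^{(1-\theta)x}.
\end{equation}
The usual symmetrization of $\mcC_4$ is justified by Lemma \ref{lem:coll} ii). In particular, both operators and their linearizations conserve energy and momentum on $X$.

\subsection{Decomposition into spherical harmonics}

Let $Q(\phi,g)=Q[\phi+g]-Q[\phi]-Q[g]$, so that $\mcL_3g=x^{-1/2}(Q(N,g)+\Lambda g)$. Let $P_\ell$ be the Legendre polynomial, and write
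\[
u=\frac{\min(x,y)}{\max(x,y)},\qquad p=P_\ell(\sqrt u),\qquad p_0=P_\ell(0),\qquad H_\ell=\sum_{k=1}^\ell\frac1k .
\]
The average of $Y_\ell$ over the circle at angle $\vartheta$ from $\hat v$ is $P_\ell(\cos\vartheta)Y_\ell(\hat v)$. For isotropic $\phi$, the operators acting on profiles of degree $\ell$ are thus $\Lambda_\ell g=-xg+2\int_x^\infty p\,g(y)\rmd y$ and
\begin{equation}\label{eq:Ql}
Q_\ell(\phi,g)=2\int_0^\infty\!\rmd y\,\Big\{\phi(|x-y|)\big[p\,g(y)-\cf(y<2x)g(x)\big]
+\big[p_0\phi(x+y)+\phi(x)\big(p\sgn(y-x)-p_0\big)\big]g(y)\Big\}.
\end{equation}
For $0\le\vep<1/2$ we regularize the line singularity by
\[
Q^\vep_\ell(\phi,g)=Q_\ell(\phi,g)-2\int_{|y-x|<\vep x}\rmd y\,\phi(|x-y|)\Big[\frac yx\,p\,g(y)-g(x)\Big].
\]
If $\phi$ is bounded and Lipschitz and $g$ is a profile from $X$, then, uniformly in $\ell$ and $\vep$,
\begin{equation}\label{eq:lower}
|Q^\vep_\ell(\phi,g)(x)|\lesssim\ln(1/x)\qquad(x\le1/2).
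\end{equation}
This is clear for any profile which is $O(\Gamma)$, because $\Gamma$ is integrable. The only other profile is $N$, for $\ell=0$, and then the kernel for $y<x$ is $\phi(x-y)+\phi(x+y)-2\phi(x)=O(y)$.

By (\ref{eq:lower}) we may replace $N$ by $1/x$ near the origin. A direct computation gives $xQ^\vep_\ell(1/x,\chi/x)=2\mcA^\vep_\ell\chi$, where
\begin{equation}\label{eq:A}
\mcA^\vep_\ell\chi(x)=\int_0^\infty\rmd y\,\Big\{\cf(|y-x|>\vep x)\frac{p\chi(y)-\chi(x)}{|x-y|}-\frac{p_0\chi(y)-\chi(x)}{x+y}\Big\}.
\end{equation}
This is an integral operator minus the constant $2\ln(1/\vep)$. Let $|\mcA^\vep_\ell|$ be obtained by replacing the kernel with its absolute value and keeping the constant. We omit $\vep$ in the limit $\vep\to0$. Substituting $y=ux$ and $y=x/u$, we find for $-1/2\le\beta<1/2$ that
\begin{equation}\label{eq:m}
|\mcA_\ell|x^\beta=-m_\ell(\beta)x^\beta,\qquad
m_\ell(\beta)=\int_0^1\rmd u\,\Big\{\frac2{1-u}-\big(u^\beta+u^{-1-\beta}\big)\Big|\frac p{1-u}-\frac{p_0}{1+u}\Big|\Big\}.
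\end{equation}
The next lemma, proved in Appendix \ref{app:leg}, singles out the dipole.

\begin{lemma}\label{lem:margin}
Each $m_\ell$ is strictly decreasing on $[-1/2,1/2)$. There is $c>0$ such that
\[
m_0(0)=0,\qquad m_1(-1/2)=0,\qquad m_\ell(1/100)\ge cH_\ell\quad\text{for all }\ell\ge2 .
\]
Moreover $1-|p|\ge(1-p)/3$, $\ \int_0^1\frac{1-p}{1-u}\rmd u\le2H_\ell$, and $\int_0^1u^{-1-b}|p-p_0|\rmd u\le3$.
\end{lemma}

We record two consequences. Let $\chi=xg$ with $|g|\le\mu_0\Gamma$ and $|Eg|\le\mu_1\Gamma$. Splitting (\ref{eq:A}) at $|y-x|=\delta x$ and using $\chi'=Eg$, we obtain
\begin{equation}\label{eq:small}
|\mcA^\vep_\ell\chi|\le\big(C\delta\mu_1+C_\delta(1+H_\ell)\mu_0\big)x^b\qquad(\vep<\delta<1/2).
\end{equation}
Next, fix $x_0>0$. If $|g|\lesssim\Gamma$, or if $\ell=0$ and $|g|\lesssim\Gamma_0$, then (\ref{eq:Ql}) and $\theta<1$ give, uniformly in $\ell$ and $\vep$,
\begin{equation}\label{eq:large}
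Q^\vep_\ell(N,g)=2\int_{\vep x<|y-x|<x/2}\rmd y\,N(|x-y|)\big(p\,g(y)-g(x)\big)+O(\Gamma(x))\qquad(x\ge x_0).
\end{equation}
Since $\mcA_0^\vep1=0$, (\ref{eq:lower}), (\ref{eq:small}) and (\ref{eq:large}) imply $|Q^\vep_\ell(N,g)|\lesssim(1+H_\ell)\Gamma$ for profiles from $X$.

Finally, let $g=\alpha N+r$ and $a=1+\alpha$. From $Q[N]+\Lambda N=0$ we get the identity
\begin{equation}\label{eq:id}
\mcC_3[N+g]=a\,\mcL_3g+x^{-1/2}\big(Q[r]-\alpha\Lambda r\big).
\end{equation}
Summing the preceding bound over $\ell$ and using Lemma \ref{lem:coll}, we see that every regular solution satisfies
\begin{equation}\label{eq:dt}
|\partial_tf|\lesssim V\Gamma .
\end{equation}

\subsection{The spectral gap}

Let $(g,h)_*=\int gh\,[N(1+N)]^{-1}\dv$. Since $\theta>1/2$, we have $\norm g_*\lesssim\norm g_Y\lesssim\norm g_X$. For isotropic functions the following gap is due to \cite[Theorem 2.2]{BL}; we include a short proof of that case as well.

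\begin{lemma}\label{lem:gap}
There is $c>0$ such that $(g,\mcL g)_*\le-c\,\bn\norm g_*^2$ whenever $g\in X$ is of a single degree $\ell\ne1$ and $e[g]=0$.
\end{lemma}

\begin{proof}
Write $g=N(1+N)\psi$. Symmetrization gives $(g,\mcL_4g)_*\le0$, and by (\ref{eq:weak})
\[
\mathcal E:=-(g,\mcL_3g)_*=\iint\rmd x\,\rmd y\,\Pi(x,y)\av{(\Delta\psi)^2},\qquad \Pi=N(x)N(y)(1+N(x+y)).
\]
It suffices to consider $\psi(x)Y_\ell(\hat v)$ with $Y_\ell$ normalized.

Let $\ell\ge2$. By the addition theorem, $\av{(\Delta\psi)^2}$ is the quadratic form of the matrix $(P_\ell(\omega_i\cdot\omega_j))$ at $(\psi(x+y),-\psi(x),-\psi(y))$, where $\omega_1,\omega_2,\omega_3$ are the directions of $\xi+\eta,\xi,\eta$. This is the Gram matrix of the normalized evaluations at three points of a great circle. On that circle the harmonics of degree $\ell$ include $\rme^{{\rm i}m\vartheta}$ for $m=\ell,\ell-2,\ell-4$, and the three values of $\rme^{2{\rm i}\vartheta}$ are distinct. By Vandermonde's formula the matrix is positive definite. For $1/3\le x/y\le3$ this is uniform in $\ell$, because the matrix tends to the identity as $\ell\to\infty$. Hence
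\[
\mathcal E\gtrsim\int\rmd z\,\psi(z)^2\int_{z/4}^{3z/4}\rmd y\,\Pi(z-y,y)\gtrsim\int\rmd z\,(1+z)N(1+N)\psi^2\ge\norm g_*^2 .
\]

Let $\ell=0$ and $\chi=\psi/x$. Then (\ref{eq:Ql}) gives, as in \cite[Appendix A]{BL},
\[
\mathcal E=\frac12\iint\rmd x\,\rmd y\,j(x,y)\big(\chi(x)-\chi(y)\big)^2,\qquad
j=\frac{xy}{4\sinh\frac x2\sinh\frac y2}\Big(\frac1{\sinh\frac{|x-y|}2}-\frac1{\sinh\frac{x+y}2}\Big).
\]
The condition $e[g]=0$ says that $\chi$ has mean zero for the measure $x^{5/2}N(1+N)\rmd x$. So it suffices to bound the $L^2$ norm of $\chi$ in this measure after subtracting any constant. We take $\int_1^2\chi=0$ and $\mathcal E\le1$.

For $x,y\le2$ with $1/4\le x/y\le4$ we have $j\gtrsim1/x$. Chaining dyadic intervals shows that the mean of $\chi^2$ on $[2^{-k},2^{1-k}]$ is $O(2^k)$, and thus $\int_0^2\chi^2\sqrt x\,\rmd x\lesssim1$. For $1\le y\le x$ we have $j\gtrsim xy\rme^{-x}$. Using $y\in[1,2]$ we get $\int_1^R\chi^2\le C_R$. Using $y\in[1,x/2]$ we get
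\[
\int_4^\infty x^3\rme^{-x}\chi^2\rmd x\lesssim1+\int_1^\infty y^2\rme^{-2y}\chi^2\rmd y .
\]
For large $R$ the part $y>R$ of the last integral is absorbed on the left.
\end{proof}

\section{Global Solutions in a Weighted Banach Space}\label{sec:global}

We first state the stability theorem and the linear estimate on which it rests, and deduce the former from the latter. The normalization of the energy below only fixes the temperature of the limiting equilibrium, and it can always be achieved by scaling $v$ and $t$.

\begin{theorem}\label{thm:stab}
For every $\bn>0$ there are $\vep_0,\gamma,C>0$ with the following property. Let $G\subset O(3)$ be a group which fixes no nonzero vector, and let $M=\bn+\rho[N]$. Suppose that $f_0\ge0$ is $G$-invariant, $e[f_0]=e[N]$ and $\norm{f_0-N}_X\le\vep_0$. Then (\ref{eq:system}) has a global regular solution. It is non-negative and $G$-invariant, conserves energy and momentum, and satisfies
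\[
\norm{f_t-N}_X+|n(t)-\bn|\le C\rme^{-\gamma t}\norm{f_0-N}_X\qquad(t\ge0).
\]
On any interval $[0,T]$ it is the only $G$-invariant regular solution with these data.
\end{theorem}

\begin{proposition}\label{prop:lin}
There are $\gamma,C>0$ such that the following holds for every $T>0$. Let $g_0\in X$, and let $F_t$, $0\le t\le T$, be bounded in $Y$. Suppose that $g_0$ and all $F_t$ have zero energy and no component of degree one. Then $\partial_tg=\mcL g+F$ has a unique solution which starts from $g_0$, is bounded in $X$ and has no component of degree one. It has zero energy, and
\[
\sup_{t\le T}\rme^{\gamma t}\norm{g_t}_X\le C\Big(\norm{g_0}_X+\sup_{t\le T}\rme^{\gamma t}\norm{F_t}_Y\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
\emph{Existence.} Write $g=f-N=\alpha N+r$, $a=1+\alpha$ and $n=\bn-\rho[g]$. In the time variable defined by $\rmd\tau=(na/\bn)\rmd t$, the identity (\ref{eq:id}) turns (\ref{eq:system}) into
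\begin{equation}\label{eq:semi}
\partial_\tau g=\mcL g+\mcN(g),\qquad
\mcN(g)=\frac{\bn}{a\sqrt x}\big(Q[r]-\alpha\Lambda r\big)+\frac{\bn}{na}\mcC_4[N+g]-\mcL_4g .
\end{equation}
The nonlinearity no longer contains the line singularity. By Lemma \ref{lem:coll} iii),
\begin{equation}\label{eq:tame}
\norm{\mcN(g)}_Y\lesssim\norm g^0_X\norm g_X,\qquad
\norm{\mcN(g)-\mcN(\tilde g)}_Y\lesssim(\norm g_X+\norm{\tilde g}_X)\norm{g-\tilde g}_X .
\end{equation}
The first bound holds when $\norm g_X^0$ is small, and the second when $\norm g_X$ and $\norm{\tilde g}_X$ are small. Since $\mcN(g)$ is a linear combination of $\mcC_3[f]$, $\mcC_4[f]$ and $\mcL g$, it has zero energy. It is $G$-invariant if $g$ is.

A $G$-invariant function has no component of degree one, since that component has the form $w(x)\cdot\hat v$ with $w(x)$ fixed by $G$. So Proposition \ref{prop:lin} applies, and by uniqueness it preserves $G$-invariance. The contraction principle in the norm $\sup_\tau\rme^{\gamma\tau}\norm{g_\tau}_X$ gives a global solution of (\ref{eq:semi}) of norm $O(\norm{g_0}_X)$. As $1/2\le na/\bn\le2$, we can return to the time $t$, and the claimed bound holds with $\gamma/2$.

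\emph{Uniqueness.} Let $\tilde f=N+\tilde g$ be another $G$-invariant regular solution. Let $X'$ be defined with admissible parameters $b'<b$, $\theta'<\theta$ and $s'<s$. Since $\tilde g$ is continuous and bounded in $X$, the function $t\mapsto\norm{\tilde g_t}^0_{X'}$ is continuous. As long as it stays below a small constant, $\tilde g$ solves (\ref{eq:semi}). Proposition \ref{prop:lin} and the first bound in (\ref{eq:tame}), both used in $X'$, then give $\norm{\tilde g_t}_{X'}\lesssim\vep_0$. For small $\vep_0$ this bound therefore persists on $[0,T]$, and the second bound in (\ref{eq:tame}) gives $\tilde g=g$.

\emph{Positivity.} For small $\vep_0$ we have $f>0$ on $x\le1$ and $1+f>0$ everywhere. Let $\phi=\rme^{-x/2}$ and $\mu(t)=\sup_v(f_t)_-/\phi\lesssim\vep_0$. By (\ref{eq:dt}), $\mu$ is Lipschitz. If $\mu>0$, the supremum is attained at some $v$ with $x\ge1$, because $\theta>1/2$.

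Consider (\ref{eq:Q}) at this point. Where $f(\eta)\ge0$ we use $f(v\pm\eta)-f(v)\ge-\mu\phi(x)(\rme^{y/2}-1)$ and $\int\Gamma_0(y)(\rme^{y/2}-1)\rmd y<\infty$. Where $f(\eta)<0$ we use $|f(\eta)|\le\mu\phi(y)$ and bound the other factor by $C\Gamma_0$. The remaining terms of $Q$ and the integral in $\Lambda$ are at least $-C\mu\phi$. This gives $\mcC_3[f](v)\ge(\sqrt x-C)\mu\phi$.

Write the integrand of $\mcC_4$ as $(1+f)(1+f_1)f_2f_3-ff_1(1+f_2)(1+f_3)$ and use $\phi(x_3)=\phi(x)\rme^{(x_2-x_1)/2}$. This gives $\mcC_4[f](v)\ge-C(1+\mu\sqrt x)\mu\phi$. As $\mu$ is small and $n\ge\bn/2$, we get $\partial_tf(v)\ge-C\mu\phi$. Hence $\mu'\le C\mu$ almost everywhere, and $\mu=0$.
\end{proof}

\subsection{Solutions of the regularized evolution equation}

Fix $\ell\ne1$, and let $X_\ell$ and $Y_\ell$ be the spaces of profiles of degree $\ell$, normed without the factor $(1+\ell)^s$. Let $\mcL^\vep$ be $\mcL$ with $Q_\ell$ replaced by $Q_\ell^\vep$. For $g\in X_\ell$ put
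\[
h=Eg,\qquad Z=|h|+A_\ell|g|,\qquad \br g=\operatorname{ess\,sup}Z/\Gamma .
\]
Here $A_0=0$, and $A_\ell=A$ for $\ell\ge2$, with a constant $A\ge3$ to be chosen. Since $g=-x^{-1}\int_x^\infty h$, the quantity $\br g$ is an equivalent norm on $X_\ell$, also for $\ell=0$. The same formula gives $|g|\lesssim\br g\Gamma/x$ for $x\ge1$.

\begin{lemma}\label{lem:diss}
There are $A,c,C>0$ and a compact interval $I\subset(0,\infty)$ with the following property. For each $\ell\ne1$ and all sufficiently small $\vep>0$, the operator $\mcL^\vep:X_\ell\to Y_\ell$ is bounded. Moreover there is a function $\nu$ with $cV\le\nu\le C_\vep V$ such that, for all $g\in X_\ell$ and almost all $x$,
\begin{equation}\label{eq:diss}
\sgn(h)E\mcL^\vep g+A_\ell\sgn(g)\mcL^\vep g\le\nu\,\big(\br g\Gamma-Z\big)-cV\Gamma\br g+CV\Gamma\norm g_{L^2(I)} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
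It suffices to treat scalar profiles with constants independent of $\ell$. The resulting series of harmonics converges locally uniformly with partial sums bounded in $X$, so $\mcL$ can be applied termwise.

Suppose first that $g$ is bounded in $X_\ell$ and solves $\partial_tg=\mcL^\vep g+F$. Let $0\le\gamma\le c$, and put
\[
\mu=\sup_t\rme^{\gamma t}\br{g_t},\qquad B=\sup_t\rme^{\gamma t}\big(\norm{F_t}_{Y_\ell}+\norm{g_t}_{L^2(I)}\big),\qquad z=\rme^{\gamma t}Z/\Gamma .
\]
Since $V\ge2$ and $\nu\ge cV$, (\ref{eq:diss}) gives $\partial_tz\le\nu(\mu-z)-\frac c2V\mu+C'VB$. If $c\mu>4C'B$, the right side is at most $\nu\big((1-\frac c{4C_\vep})\mu-z\big)$. This forces $\mu=\br{g_0}$. In all cases
\begin{equation}\label{eq:apriori}
\mu\le\br{g_0}+4C'B/c .
\end{equation}
On $I$ we have $|\mcL^\vep g|\le C_\ell\br g$, uniformly in $\vep$. Hence (\ref{eq:apriori}) and Gr\"onwall's inequality bound $\mu$ in terms of $g_0$ and $F$ alone, with a constant which depends on $\ell$ and $T$ but not on $\vep$.

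Define $\mcL':X_\ell\to Y_\ell$ by $\mcL'g=-Vg$ if $\ell\ge2$, and by $E\mcL'g=-VEg$ if $\ell=0$. The equation $\partial_tg=\mcL'g+F$ is explicitly solvable. After decreasing $c$, the operator $\mcL'$ satisfies (\ref{eq:diss}), and so does every convex combination of $\mcL'$ and $\mcL^\vep$. The method of continuity, in the space of functions with $g$ bounded in $X_\ell$ and $\partial_tg$ bounded in $Y_\ell$, now gives a solution $g^\vep$ of the regularized equation.

By the Arzel\`a--Ascoli theorem a subsequence of $g^\vep$ converges locally uniformly as $\vep\to0$. By dominated convergence the limit $g$ solves $\partial_tg=\mcL g+F$, and it inherits (\ref{eq:apriori}). Any solution bounded in $X_\ell$ has zero energy, so Lemma \ref{lem:gap} gives
\[
\frac{\rmd}{\rmd t}\norm g_*\le-c\bn\norm g_*+C\norm F_{Y_\ell}.
\]
This proves uniqueness. For small $\gamma$ it also bounds the term $\norm{g_t}_{L^2(I)}$ in (\ref{eq:apriori}), uniformly in $\ell$ and $T$.
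\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:diss}]
Let $\br g=1$. The regularization respects scaling, so $EQ_\ell^\vep(\phi,g)=Q^\vep_\ell(E\phi,g)+Q^\vep_\ell(\phi,Eg)$. With $S=\bn x^{-1/2}Q_\ell^\vep(N,\cdot)$ and $\nu_0=\bn\sqrt x+\nu_4$ we obtain
\begin{equation}\label{eq:split}
\mcL^\vep g=Sg-\nu_0g+R_0,\qquad E\mcL^\vep g=Sh-\tfrac12Sg-\nu_0h+R_1 .
\end{equation}
The remainder $R_0$ consists of $K_4g$ and the integral in $\Lambda_\ell$, and $R_1=ER_0-x\nu_0'g+\bn x^{-1/2}Q^\vep_\ell(EN,g)$. The function $EN$ is bounded, Lipschitz and $O(x\rme^{-x})$ at infinity. By Lemma \ref{lem:coll} iv), (\ref{eq:lower}) and the bound $|g|\lesssim\Gamma/x$ at infinity, the ratios $R_i/(V\Gamma)$ are bounded and tend to zero at both ends, uniformly in $g$, $\ell$ and $\vep$. The boundedness of $\mcL^\vep$ follows from (\ref{eq:split}). We prove (\ref{eq:diss}) in three regions.

\emph{a) Small $x$.} By (\ref{eq:lower}) we may replace $N$ by $1/x$ in $S$. Then $Sg=2\bn x^{-3/2}\mcA_\ell^\vep\chi$ with $\chi=xg$, and $Sh=2\bn x^{-3/2}\mcA^\vep_\ell(xh)$. We take $\nu=\nu_0+4\bn x^{-1/2}\ln(1/\vep)$.

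Let $\ell\ge2$. Since $Z(y)\le y^{b-1}$, (\ref{eq:m}) gives, as $\vep\to0$,
\[
\sgn(h)\mcA^\vep_\ell(xh)+A\sgn(g)\mcA_\ell^\vep\chi\le2\ln(1/\vep)\,x(\Gamma-Z)-\big(m_\ell(b)+o(1)\big)x^b .
\]
By Lemma \ref{lem:margin}, $m_\ell(b)\ge cH_\ell$. We apply (\ref{eq:small}) with $\mu_1=1$ and $\mu_0=1/A$, choosing first $\delta$ small and then $A$ large. This makes $|\mcA_\ell^\vep\chi|\le m_\ell(b)x^b$ for all $\ell\ge2$, so the term $\frac12Sg$ uses at most half of the margin.

Let $\ell=0$. Then $\mcA^\vep_0\chi=\int k^\vep(x,y)(\chi(y)-\chi(x))\rmd y$, and $k^\vep=2\min(x,y)/|x^2-y^2|$ for $|y-x|>\vep x$. Since $\chi'=h$,
\[
\mcA^\vep_0(xh)-\tfrac12\mcA^\vep_0\chi=-2\ln(1/\vep)\,xh(x)+\int_0^\infty\rmd y\,\big[yk^\vep(x,y)-\tfrac12K^\vep(x,y)\big]h(y).
\]
Here $K^\vep(x,y)=-\int_0^yk^\vep(x,\cdot)$ for $y<x$, and $K^\vep(x,y)=\int_y^\infty k^\vep(x,\cdot)$ for $y>x$. The bracket is clearly positive for $y<(1-\vep)x$. It is also positive for $y>(1+\vep)x$, where $K^\vep=2\operatorname{artanh}(x/y)\le2xy/(y^2-x^2)=yk^\vep$. The remaining interval contributes $O(\vep\ln\vep)x^b$. Up to this error, the modulus of the integral is therefore largest for $h=y^{b-1}$, that is, for $\chi=y^b/b$. Thus
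\[
\sgn(h)\big[\mcA^\vep_0(xh)-\tfrac12\mcA_0^\vep\chi\big]\le2\ln(1/\vep)\,x(\Gamma-Z)+\Big(\big(\tfrac1{2b}-1\big)m_0(b)+o(1)\Big)x^b ,
\]
and $m_0(b)<0$ by Lemma \ref{lem:margin}.

In both cases the margin is at least $cV\Gamma$. It absorbs the remainders on an interval $(0,x_0]$ which does not depend on $\ell$ or $\vep$.

\emph{b) Large $x$.} For $x\ge x_0$ let
\[
d(x)=\int_{\vep x<|y-x|<x/2}N(|x-y|)\,\rmd y,\qquad q(x)=\int_{\vep x<|y-x|<x/2}N(|x-y|)(1-p)\,\rmd y ,
\]
and take $\nu=\nu_0+2\bn x^{-1/2}d$. By (\ref{eq:large}) and the Lipschitz bound on $g$, we have $|Q^\vep_\ell(N,g)|\le(2q/A+C)\Gamma$. Since $1-|p|\ge(1-p)/3$, the integral of $N(|x-y|)|p|\Gamma(y)$ over the same set is at most $(d-q/3+C)\Gamma(x)$. As $A\ge3$, the left side of (\ref{eq:diss}) is at most
\begin{equation}\label{eq:mid}
\nu(\Gamma-Z)-\nu_0\Gamma-\tfrac13\bn x^{-1/2}q\,\Gamma+Cx^{-1/2}\Gamma+|R_1|+A|R_0| .
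\end{equation}
Since $\nu_0\ge\bn\sqrt x$, this proves (\ref{eq:diss}) for $x\ge x_1$, with $x_1$ independent of $\ell$ and $\vep$.

\emph{c) The interval $[x_0,x_1]$.} Here the positive terms in (\ref{eq:mid}) after the first are bounded by a fixed constant. As $\ell\to\infty$, $p\to0$ locally uniformly in $u<1$. Hence $q$ is as large as we please for $\ell\ge\ell_0$ and small $\vep$, and (\ref{eq:diss}) follows for these $\ell$.

For $\ell<\ell_0$, let $I=[x_0/2,3x_1/2]$. In (\ref{eq:large}), the integrals of $Np\,g$ and of $Np\,h$ over $\delta x<|y-x|<x/2$ are at most $C_\delta\sup_I|g|$; for the second one, integrate by parts. Estimating them in this way, instead of by $Z\le\Gamma$, improves (\ref{eq:mid}) by $(c\ln(1/\delta)-C)\Gamma$ at the cost of $C_\delta\sup_I|g|$. We fix a small $\delta$. Finally we use $\sup_I|g|\le\delta'+C_{\delta'}\norm g_{L^2(I)}$, which holds for every $\delta'>0$ because $\br g=1$.
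\end{proof}

\section{Non-existence of Solutions Caused by the Dipole Mode}\label{sec:dipole}

We again state the results first. No smallness is assumed in the following theorem, and the parameters $b,\theta,s$ are arbitrary.

\begin{theorem}\label{thm:non}
Let $n_0>0$ and $f_0=N+\vphi$, where $\vphi\in C_c^\infty(\R^3\setminus\{0\})$ and
\begin{equation}\label{eq:force}
\mathcal F:=\int_{\R^3}\vphi(v)\frac v{|v|^3}\,\rmd v\neq0 .
\end{equation}
Then there is no $T>0$ for which (\ref{eq:system}) has a regular solution on $[0,T]$ starting from $(f_0,n_0)$.
\end{theorem}

Condition (\ref{eq:force}) holds outside a closed subspace of codimension three. If $G$ fixes a vector $\omega\ne0$, then $\vphi=\zeta(x)\,\omega\cdot v$ is $G$-invariant and has zero mass and energy. It satisfies (\ref{eq:force}) for any nonzero bump function $\zeta\ge0$, however small. We thus obtain:

\begin{corollary}
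The conclusion of Theorem \ref{thm:stab} holds for a group $G\subset O(3)$ if and only if $G$ fixes no nonzero vector.
\end{corollary}

For the second theorem we allow rough densities and a moving condensate. Let $K\ge1$. A family $F_t=n(t)\delta_{u(t)}+f_t\,\dv$, with $n$ and $u$ continuous, is a \emph{$K$-solution} if it has the following properties, where $\tilde f_t=f_t(u(t)+\cdot)$.
\begin{itemize}
\item It satisfies $n\ge1/K$ and $\ \cf(x\le4)/(Kx)\le\tilde f_t\le Kx^{-1}(1+x)^{-2}$.
\item It conserves mass, momentum and energy, and for $\phi\in C_c^\infty(\R^3)$, in the sense of distributions in $t$,
\begin{equation}\label{eq:measure}
\frac{\rmd}{\rmd t}\int\phi\,\rmd F_t=\int\phi\,\mcC_4[f_t]\,\dv+n\iint\rmd x\,\rmd y\,\av{J[\tilde f_t]\,\Delta\big(\phi(u+\cdot)-\phi(u)\big)}.
\end{equation}
\item With $\mathsf s(f)=(1+f)\ln(1+f)-f\ln f$ and $w=\ln(1+1/\tilde f)$, it satisfies the entropy inequality
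\[
\int\mathsf s(f_t)\,\dv-\int\mathsf s(f_0)\,\dv\ge\int_0^tn(t')D(t')\,\rmd t',\qquad D=\iint\rmd x\,\rmd y\,\av{J[\tilde f]\,\Delta w}\ge0 .
\]
\end{itemize}

\begin{theorem}\label{thm:weak}
Let $n_0>0$ and $\omega\in S^2$. There are $K_j\to\infty$, $T_j\to0$ and functions $\vphi_j\to0$ in the Schwartz space such that no $K_j$-solution on $[0,T_j]$ starts from $n_0\delta_0+(N+\vphi_j)\dv$. The $\vphi_j$ vanish near the origin, depend only on $|v|$ and $\omega\cdot v$, and satisfy $N+\vphi_j>0$.
\end{theorem}

\subsection{Regular solutions: the proof of Theorem \ref{thm:non}}

Suppose that a regular solution exists, and restrict it to $[0,T]$ with $T$ small. Constants may depend on the solution, but not on $T$. We use the variable $\chi=x^{3/2}(f-f_0)$, whose dipole part is, for small $x$, the local drift velocity. Put
\[
\mcJ_\ell=\sqrt x\,\mcA_\ell\,x^{-1/2},\qquad B_0=T\sqrt x+T^2,\qquad \mu=\sup_{t\le T,\ x>0}|\chi|_0/B_0,\qquad \omega=\mathcal F/|\mathcal F| .
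\]
The bound in $X$ and (\ref{eq:dt}) give
\begin{equation}\label{eq:ext}
|\chi|_0\lesssim\min(\sqrt x,T),\qquad n(t)=n_0+O(T).
\end{equation}
In particular $\mu<\infty$. We will show that the drift is nevertheless of order $T^2$ at $x=T^{9/2}$, which contradicts (\ref{eq:ext}).

\begin{lemma}\label{lem:source}
There are $x_*,\kappa\in(0,1)$ and $\sigma_0>0$ such that, for small $T$, in the region $\Omega=\{t\le T,\ T^5\le x\le x_*\}$,
\begin{equation}\label{eq:chi}
\partial_t\chi_\ell=2nx^{-1/2}\mcJ_\ell\chi_\ell+\sqrt x\,S_\ell+R_\ell\qquad(\ell\ge0).
\end{equation}
Here $|S|_0\lesssim1$, the spherical average of $(\omega\cdot\hat v)S$ is at least $\sigma_0$, and $|R|_0\lesssim T^\kappa(1+\mu)x^{-1/2}B_0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:non}]
Let $\mathcal P_\ell=\partial_t-2nx^{-1/2}|\mcJ_\ell|$, where $|\mcJ_\ell|=\sqrt x\,|\mcA_\ell|\,x^{-1/2}$. By (\ref{eq:m}), $|\mcJ_\ell|x^\beta=-m_\ell(\beta-\frac12)x^\beta$. If $|g|\le U$ everywhere and $\pm g=U$ at a point, then $\pm\mcJ_\ell g\le|\mcJ_\ell|U$ at that point. By considering the first time of contact, we may therefore compare scalar solutions of (\ref{eq:chi}) with strict barriers in $\Omega$, provided the ordering holds at $t=0$ and for $x\notin(T^5,x_*)$.

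\emph{Upper bound.} Let $\delta=\kappa/10$ and
\[
B=(T+t)\sqrt x+C_1Tt+T^2(1-x^\delta).
\]
For small $T$, $B$ is comparable to $B_0$ for all $x>0$. Lemma \ref{lem:margin} gives $m_\ell(0)\ge m_1(0)$. It also gives $m_\ell(-\frac12)-m_\ell(\delta-\frac12)x^\delta\gtrsim x^\delta$ for $x\le x_*$, uniformly in $\ell$. Indeed, for $\ell=1$ the first term vanishes and $m_1(\delta-\frac12)<0$, while for $\ell\ne1$ the expression is at least $m_\ell(-\frac12)(1-x_*^\delta)$. For large $C_1$ we conclude that, in $\Omega$,
\begin{equation}\label{eq:PB}
\mathcal P_\ell B\gtrsim\sqrt x+T+T^2x^{\delta-1/2}\ge\sqrt x+T^{5\delta}x^{-1/2}B_0 .
\end{equation}
By (\ref{eq:ext}), $|\chi|_0\lesssim B$ for $x\notin(T^5,x_*)$, and $\chi=0$ at $t=0$. Comparing each scalar component of $\chi$ with a multiple of $B$ gives $\mu\le C+CT^{\kappa/2}(1+\mu)$. Hence $\mu\lesssim1$, and $|R|_0\lesssim T^{\kappa/2}\mathcal P_1B$ in $\Omega$.

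\emph{Lower bound.} Let $\bar\chi$ be the spherical average of $(\omega\cdot\hat v)\chi$. For $\ell=1$ the kernel is positive, and (\ref{eq:A}) gives
\[
\mcJ_1g(x)=|\mcJ_1|g(x)=\int_0^1\frac{g(ux)+g(x/u)-2g(x)}{1-u}\,\rmd u .
\]
Thus $\mcJ_11=\mcJ_1\ln x=0$ and $\mcJ_1\sqrt x=\sigma\sqrt x$, with $\sigma=-m_1(0)>0$. Define
\[
U=\frac{\sigma_0}2\Big(t\sqrt x+\sigma n_0t^2+\sigma n_0T^2\frac{\ln x}{5\ln(1/T)}\Big)-C_2Tx^{3/4}-T^\delta B .
\]
At $t=0$ we have $U<0=\bar\chi$ for $x\le x_*$. For $x\ge x_*$ we have $U<\bar\chi$ by (\ref{eq:ext}), if $C_2$ is large. For $x\le T^5$ the parenthesis is at most $T\sqrt x$, so $U\le-cT^{2+\delta}<\bar\chi$, because $|\bar\chi|\lesssim T^{5/2}$ there. In $\Omega$,
\[
\mathcal P_1U\le\frac{\sigma_0}2\sqrt x+C(T^2+Tx^{1/4})-T^\delta\mathcal P_1B,\qquad
\mathcal P_1\bar\chi\ge\sigma_0\sqrt x-CT^{\kappa/2}\mathcal P_1B .
\]
By (\ref{eq:PB}), $T^2+Tx^{1/4}\lesssim T^{1/2}(T+\sqrt x)\lesssim T^{1/2}\mathcal P_1B$. Therefore $\mathcal P_1U<\mathcal P_1\bar\chi$ for small $T$, and $U\le\bar\chi$ in $\Omega$. At $t=T$ and $x=T^{9/2}$ this gives
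\[
\bar\chi\ge\Big(\frac{\sigma_0\sigma n_0}{20}-o(1)\Big)T^2 .
\]
But (\ref{eq:ext}) gives $|\bar\chi|\lesssim T^{9/4}$ at the same point. This is impossible for small $T$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:source}]
Let $z=f-f_0$. Since $xQ_\ell(1/x,z_\ell)=2x^{-1/2}\mcJ_\ell\chi_\ell$, equation (\ref{eq:chi}) holds with $R=nxQ[z]$ and
\[
S=nx\,\mcC_3[f_0]+x\,\mcC_4[f_0]+x\big(\mcC_4[f]-\mcC_4[f_0]\big)+n\sqrt x\,\big(Q(N-1/x,z)+Q(\vphi,z)+\Lambda z\big).
\]

\emph{Smallness of $z$.} We have $z=\alpha(t)N+O(\Gamma)$, and $|z|\lesssim TV\Gamma$ by (\ref{eq:dt}). At $x=T^2$ these give $|\alpha|\lesssim T^{2b}$. Using the first bound for $x\le T^2$ and the second for $x\ge T^2$, we get $|z|\lesssim T^{2b}(1+\sqrt x)\Gamma_0$. Fix $s'\in(3,s)$. Interpolation with $|z|_s\lesssim\Gamma_0$ gives
\begin{equation}\label{eq:z}
|z|_{s'}\lesssim T^{2\kappa}(1+\sqrt x)\Gamma_0,\qquad \kappa=b(1-s'/s).
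\end{equation}

\emph{The term $R$.} In the two terms of (\ref{eq:Q}) which contain differences, the range $y<T^{20}$ contributes $O(T^{10}x^{-3/2})$, by the Lipschitz bound on $z$. All that remains is a sum of integrals of products of two factors. One factor is evaluated at an energy at least $x/2$, and is $O(\mu x^{-3/2}B_0(x))$ in $|\cdot|_0$. The other is integrated over energies above $T^{20}$, and by (\ref{eq:z}) its integral is $O(T^{2\kappa}\ln(1/T))$ in $|\cdot|_{s'}$. Lemma \ref{lem:coll} i) gives the stated bound on $R$.

\emph{The terms of $S$ which contain $z$.} By Lemma \ref{lem:coll} ii), used with a smaller $\theta$, the third term is $O(T^{2b}\ln^2x)$. By (\ref{eq:lower}), $Q(N-1/x,z)$ and $\Lambda z$ are $O(\ln(1/x))$. Since $\vphi$ vanishes near the origin, for small $x$
\[
Q(\vphi,z)=2z(v)\int_0^\infty\rmd y\,\av{\vphi(v+\eta)-\vphi(\eta)}_++O(1)=O(T^{2b}x^{-1/2}+1).
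\]
In $\Omega$ all these terms of $S$ are thus as small as we please, if $x_*$ and then $T$ are small.

\emph{The term $x\,\mcC_4[f_0]$.} Subtract $\mcC_4[N]=0$. The terms without the factor $N(x)$ contain a bounded factor $\vphi$ and are $O(\ln^2x)$, by (\ref{eq:log}). Thus
\[
\mcC_4[f_0]=N(x)\int\rmd\Sigma\,\big[2N_2(\vphi_3-\vphi_1)-2\vphi_2N_1+\vphi_2\vphi_3-2\vphi_2\vphi_1-\vphi_1\big]+O(\ln^2x).
\]
We claim that the integral has a limit as $v\to0$. For fixed $v_2$, the velocities $v_3$ and $v_1$ run over the planes orthogonal to $v_2-v$ through $v$ and through $v_2$, with the weight $(2\pi^2|v_2-v|)^{-1}$. The integrals of $\vphi$ over these two planes differ by $O(|v_2-v|)$, so dominated convergence applies to the first term. In the next three terms $|v_2|$ is bounded below, and the plane of $v_1$ stays away from the origin. The last term equals $-\int\vphi(v_1)|v-v_1|\,\dv_1$. This proves the claim. Hence $x\,\mcC_4[f_0]$ is a constant plus $o(1)$, and a constant has no dipole part.

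\emph{The term $x\,\mcC_3[f_0]$.} Subtracting $\mcC_3[N]=0$, we find
\[
x\,\mcC_3[f_0]=2\sqrt x\,N(x)\int_0^\infty\!\rmd y\,\av{\vphi(v+\eta)-\vphi(\eta)}_++O(\sqrt x)=2\Phi(\hat v)+O(\sqrt x),
\]
where $\Phi(\hat v)=\pi^{-1}\int\delta(\hat v\cdot\eta)\,\hat v\cdot\nabla\vphi(\eta)\,\rmd\eta$. Integrating over the sphere with its surface measure, and then by parts,
\[
\int_{S^2}\hat v\,\Phi(\hat v)\,\rmd\hat v=\int\frac{\nabla\vphi-\hat\eta\,(\hat\eta\cdot\nabla\vphi)}{|\eta|}\,\rmd\eta=2\mathcal F .
\]
So the spherical average of $(\omega\cdot\hat v)S$ is arbitrarily close to $n_0|\mathcal F|/\pi$, and we may take $\sigma_0=n_0|\mathcal F|/4$.
\end{proof}

\subsection{Weak solutions: the proof of Theorem \ref{thm:weak}}

A Rayleigh--Jeans singularity carries no flux of momentum, so it cannot accelerate the condensate.

\begin{lemma}\label{lem:pin}
For every $K$-solution, $u(t)$ is constant.
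\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
For small $\lambda>0$ let $R=(\ln(1/\lambda))^{-4}$ and $K=R^{-1/10}$. Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put
\[
f_0=N\big(x-\lambda\zeta(|v|/R)\,\omega\cdot v\big).
\]
Then $f_0-N\to0$ in the Schwartz space as $\lambda\to0$. We show that a $K$-solution on $[0,T]$ with this datum has $T\lesssim1/\ln(1/\lambda)$, with an absolute constant. This proves the theorem.

By Lemma \ref{lem:pin}, $u=0$. Let $w_*=x-\lambda\omega\cdot v$. Then $\int w_*f_t\,\dv$ is conserved, since the condensate does not contribute to it. For $|v|>2\lambda$ put $f_*=N(w_*)$, and define
\[
\mathcal H(t)=\int_{|v|>2\lambda}\big[w_*(f_t-f_*)-\mathsf s(f_t)+\mathsf s(f_*)\big]\dv .
\]
The integrand is non-negative, because $\mathsf s$ is concave and $\mathsf s'(f_*)=w_*$. At $t=0$ it vanishes for $|v|\ge2R$ and is $O(\lambda^2/x)$ elsewhere, so $\mathcal H(0)\lesssim\lambda^2R$. The integral of $|w_*|f_t+\mathsf s(f_t)$ over $|v|\le2\lambda$ is $O(K\lambda^3\ln(1/\lambda))$. The entropy inequality therefore gives
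\begin{equation}\label{eq:H}
\mathcal H(t)+K^{-1}\int_0^tD\,\rmd t'\lesssim\lambda^2R .
\end{equation}

Let $U(x)\,\omega\cdot v$ be the component of $w$ along the harmonic $\omega\cdot\hat v$, and let $U_k$ be the mean of $U$ over $[2^{-k},2^{1-k}]$. The lower bound on $f$ gives $0\le w\le Kx$ for $x\le4$. Hence $|U|\lesssim K\sqrt x$, and $|U_L|\le\lambda/4$ for some $L\lesssim\ln(1/\lambda)$. On $1\le x\le2$ the integrand of $\mathcal H$ is at least $c\min(|w-w_*|^2,1)\gtrsim K^{-2}|w-w_*|^2$. By (\ref{eq:H}), $|U_0+\lambda|\lesssim K\lambda\sqrt R$, which is less than $\lambda/4$ for small $\lambda$. Thus $|U_0-U_L|\ge\lambda/2$ at all times.

We have $J[f]=f(\xi)f(\eta)(1+f(\xi+\eta))(1-\rme^{-\Delta w})$, and $\Delta w\le4K$ when $x+y\le4$. On this set it follows that $J[f]\Delta w\gtrsim K^{-4}(\Delta w)^2/(xy(x+y))$. Orthogonal harmonics give orthogonal contributions to $\Delta w$, so
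\[
\av{(\Delta w)^2}\ge\tfrac13x\big(U(x+y)-U(x)\big)^2+\tfrac13y\big(U(x+y)-U(y)\big)^2 .
\]
Restricting $x$ and $x+y$ to adjacent dyadic intervals, we obtain
\[
D\gtrsim K^{-4}\sum_{k=0}^{L-1}(U_k-U_{k+1})^2\gtrsim K^{-4}\lambda^2/L .
\]
Now (\ref{eq:H}) gives $T\lesssim K^5RL\lesssim1/\ln(1/\lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pin}]
Here constants may depend on $K$. Fix $t_0$ and a small $r>0$. Use (\ref{eq:measure}) with the vector-valued function $\phi(v)=r\phi_0((v-u(t_0))/r)$, where $\phi_0\in C_c^\infty$ and $\phi_0(v)=v$ for $|v|\le1$. Suppose that $|u-u(t_0)|\le r$.

Then $\int|\phi|f\,\dv\lesssim r^2$. The bound $|\mcC_4[\tilde f]|\lesssim x^{-1}\ln^2x$ of Appendix \ref{app:coll} holds for the present tails as well, so the first term in (\ref{eq:measure}) is $O(r^2\ln^2r)$. In the second term we have $|J|\lesssim(xy)^{-1}(1+x)^{-1/2}(1+y)^{-1/2}$, and the difference of $\phi$ is
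\[
O\big(\min(\sqrt x,\sqrt y,r)\big)=O\big(\min(\sqrt x,r)^{1/2}\min(\sqrt y,r)^{1/2}\big).
\]
That term is therefore $O(r\ln^2r)$. It follows that $n(t)|u(t)-u(t_0)|\lesssim r^2+|t-t_0|\,r\ln^2r$. By continuity, the assumption $|u-u(t_0)|\le r$ persists for $|t-t_0|\le r$. Taking $r=|t-t_0|$ shows that $u'(t_0)=0$.
\end{proof}

\appendix
\section*{Appendices}
\renewcommand{\thesection}{\Alph{section}}

\section{Estimates for the Collision Integrals}\label{app:coll}

\begin{proof}[Proof of Lemma \ref{lem:coll}]
i) For a function $F$ on $SO(3)$, let $F_j$ be its Peter--Weyl components and $|F|_s=\sup_j(1+j)^s\norm{F_j}_{L^2}$. We have $\norm{F_j}_\infty\le(2j+1)\norm{F_j}_{L^2}$, and $F_jG_k$ has a component of degree $\ell$ only if $|k-\ell|\le j$. Since $\sum_j(2j+1)^2(1+j)^{-s'}<\infty$ for $s'>3$, this gives $|FG|_0\lesssim|F|_{s'}|G|_0$. Taking the supremum norm of the factor of lower degree, and using $\max(j,k)\ge\ell/2$, it also gives $|FG|_s\lesssim|F|_s|G|_s$.

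Fix $v$ and evaluate a collision term at $\mathsf Rv$, with $\mathsf R\in SO(3)$. By rotation invariance the result is an integral of products of the functions $\mathsf R\mapsto g(\mathsf Rv_i)$, over the collisions of $v$. Such a function has norm $|g(x_i)|_s$. The claim follows from the triangle inequality.

ii) On isotropic functions $\rmd\Sigma$ reduces to $W\rmd x_2\rmd x_3$, with $W=\min(x,x_1,x_2,x_3)^{1/2}x^{-1/2}$ \cite{ST}. Any two of $x_1,x_2,x_3$ can serve as the variables of integration. For $i\ne j$,
\begin{equation}\label{eq:log}
\int\rmd\Sigma\,\Gamma_0(x_i)\Gamma_0(x_j)\le\Big(\int_0^\infty\min(1,y/x)^{1/4}\Gamma_0(y)\,\rmd y\Big)^2\lesssim
\begin{cases}1+\ln^2x,&x\le2,\\ x^{-1/2},&x\ge2.\end{cases}
\end{equation}
Also $\int\rmd\Sigma\,\Gamma_0(x_1)\lesssim1+\sqrt x$, because $x_2\le x+x_1$. This covers all terms except $f_2f_3(1+f_1)$. There we may assume $x_3\ge x_2$, so that $x_3\ge x/2$. For $x\le2$ we use (\ref{eq:log}), together with $\Gamma_0(x_3)\lesssim1/x$ in the cubic term. For $x\ge2$ we use
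\[
\Gamma_0(x_2)\Gamma_0(x_3)\lesssim(1+1/x_2)\,\rme^{-\theta x_1}\Gamma_0(x),\qquad W\le x^{-1/2}\min(x_1,x_2)^{1/2},
\]
and the integration over $x_2\le x+x_1$ gives $O(\sqrt x\,\Gamma_0)$.

iii) Each multilinear term is homogeneous under a simultaneous dilation of its arguments. So $x\partial_x$ acts on it by the Leibniz rule, up to a multiple of the term itself. The claim for $\mcC_4$ now follows from i) and ii). Since $\Gamma$ is decreasing and integrable, each product in (\ref{eq:Q}) has an integral of size $O((1+x)\Gamma)$ when both factors are $O(\Gamma)$. The same bound holds for $\Lambda$.

iv) The coefficient of $-g(v)$ in $\mcL_4g$ is
\[
\nu_4=\int\rmd\Sigma\,\big[N_1(1+N_2+N_3)-N_2N_3\big]=N^{-1}\int\rmd\Sigma\,N_2N_3(1+N_1)\ge0 .
\]
Its bounds, and the claim for $K_4$ as $x\to0$, follow from the proof of ii) and the Leibniz rule. For large $x$, note that $N+|xN'|\lesssim\rme^{-cx}\Gamma_0$ for some $c>0$, and that each term of $K_4$ has such a factor at $x$, $x_2$ or $x_3$. If it is at $x$ or at $\max(x_2,x_3)$, we gain $\rme^{-cx/2}$. If it is at $\min(x_2,x_3)$, the last integration in ii) converges, and the bound improves to $O(x^{-1/2}\Gamma_0)$. The kernel in degree $\ell$ is dominated by the isotropic majorant, so the estimates are uniform in $\ell$.
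\end{proof}

\section{Computations with Legendre Polynomials}\label{app:leg}

\begin{proof}[Proof of Lemma \ref{lem:margin}]
Monotonicity follows from $u^\beta+u^{-1-\beta}=2u^{-1/2}\cosh\big((\beta+\frac12)\ln u\big)$. The integrands defining $m_0(0)$ and $m_1(-\frac12)$ vanish identically.

Write $P=P_\ell$ and $W(z)=\int_{-1}^1\frac{P(t)-P(z)}{t-z}\rmd t$. We use two classical facts. First, $W(1)=2H_\ell$. Second, the Legendre function of the second kind $\tilde P=P\operatorname{artanh}z-W/2$ satisfies $(1-z^2)(P\tilde P'-P'\tilde P)=1$.

Since $P$ is orthogonal to $(1-P)/(1-t)$, we have $\int_{-1}^1\frac{1-P^2}{1-t}\rmd t=W(1)$. By parity, $\int_0^1\frac{1-P^2}{1-t^2}\rmd t=H_\ell$. With $u=t^2$ this gives
\begin{equation}\label{eq:B1}
\int_0^1\frac{1-p^2}{1-u}\rmd u=2H_\ell-2\int_0^1\frac{1-P^2}{1+t}\rmd t\ge2H_\ell-2\ln2,\qquad
\int_0^1\frac{1-p}{1-u}\rmd u\le W(1)=2H_\ell .
\end{equation}
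Next write $(P(t)-p_0)/t=Z_1(t)=P'(0)+tZ_2(t)$. Then $\int_{-1}^1Z_1=W(0)$, $\int_{-1}^1Z_2=W'(0)$, and $P$ is orthogonal to $Z_2$. The Wronskian identity at $z=0$ yields
\[
\int_{-1}^1Z_1^2\,\rmd t=P'(0)W(0)-p_0W'(0)=2(1-p_0^2).
\]
By the Cauchy--Schwarz inequality, for $\beta<1/4$,
\begin{equation}\label{eq:B2}
\int_0^1u^{-1-\beta}|p-p_0|\,\rmd u=2\int_0^1t^{-2\beta}|Z_1|\,\rmd t\le2\Big(\frac{1-p_0^2}{1-4\beta}\Big)^{1/2}.
\end{equation}

Now take $\beta=1/100$. We have
\[
u^\beta+u^{-1-\beta}\le u^{-\beta}\,\frac{1+u}u,\qquad
\frac{1+u}u\Big(\frac p{1-u}-\frac{p_0}{1+u}\Big)=\frac{2p}{1-u}+\frac{p-p_0}u .
\]
Using also $2(1-|p|)\ge1-p^2$, we obtain
\[
m_\ell(\beta)\ge\int_0^1\frac{1-p^2}{1-u}\rmd u-2\int_0^1\frac{u^{-\beta}-1}{1-u}\rmd u-\int_0^1u^{-1-\beta}|p-p_0|\,\rmd u .
\]
The middle term equals $2\sum_{k\ge1}\beta/(k(k-\beta))<0.04$. For $\ell=2$ the first integral is $15/8$ and $p_0=-1/2$, so (\ref{eq:B2}) gives $m_2(\beta)\ge1.875-0.04-1.77>0$. For $\ell\ge3$, (\ref{eq:B1}) and (\ref{eq:B2}) give
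\[
m_\ell(\beta)\ge2H_\ell-1.39-0.04-2.05=2H_\ell-3.48 ,
\]
and $2H_3=11/3>3.48$. This proves $m_\ell(1/100)\ge cH_\ell$.

Finally, for $t\in[0,1]$ there are three unit vectors whose mutual scalar products all equal $t$. The matrix $(P(\omega_i\cdot\omega_j))$ is positive semidefinite, so $3+6P(t)\ge0$. Thus $p\ge-1/2$, which implies $1-|p|\ge(1-p)/3$.
\end{proof}

\end{document}
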